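\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RS}{\mathfrak{R}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Semiclassical limit of the three-wave resonant interaction
equations for all times\\ (case of piecewise constant data)}
\author{Claude}
\date{Autonomous unpublished manuscript}
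\maketitle

\begin{abstract}
We study the semiclassical limit of the three-wave resonant interaction
equations in the soliton regime. For every piecewise constant initial
datum we prove that the three intensities of the exact solution converge
weakly in the whole $(x,t)$-plane. The packets may overlap, and no
genericity condition is imposed. The limit is described by an extremal
problem for subharmonic functions on a compact Riemann surface built from
the data. The proof orders branches by size, as in Hermite-Pad\'e
approximation, and has a step resembling the global opening of lenses. It also
gives the limits of the conserved densities of the $n$-wave system and of
the mass density of the focusing Manakov system.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{The three-wave equations and statement of the problem}
Let $v_1>v_3>v_2$ be real and let $\hbar>0$. The \textit{three-wave
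resonant interaction equations}
\begin{equation}\label{twri}
\begin{aligned}
 \hbar(\partial_t+v_1\partial_x)q_1&=\bar q_2q_3,\\
 \hbar(\partial_t+v_2\partial_x)q_2&=\bar q_1q_3,\\
 \hbar(\partial_t+v_3\partial_x)q_3&=-q_1q_2
\end{aligned}
\end{equation}
describe two daughter waves $q_1,q_2$ and a pump $q_3$ in a medium with a
quadratic nonlinearity \cite{KRB}. Our ordering of the velocities selects
the \textit{soliton regime}, in which the $3\times3$ Lax operator is not
self-adjoint. In the \textit{semiclassical limit} the initial data are
fixed and $\hbar\to0$. We ask:
\begin{itemize}
\item Do the intensities $|q_j|^2$ have weak limits after the waves have
 met, and for how long?
\item Which problem, free of $\hbar$, determines these limits?
\item How do the solutions of the Lax pair grow as $\hbar\to0$?
\end{itemize}
We answer these questions for all times when the data are \textit{step
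functions}, that is, complex constants on finitely many bounded intervals
and zero elsewhere. This class is dense in $L^2(\R)$ and contains all
configurations of rectangular packets.

\subsection{An example. The type of convergence}\label{sec:ex}
Suppose that $(q_1,q_2,q_3)=(A,B,0)$ on an interval at $t=0$, with $A>B>0$.
In the triangle determined by this interval,
\[
 q_1=A\operatorname{dn}(At/\hbar),\quad q_2=B\operatorname{cn}(At/\hbar),
 \quad q_3=-B\operatorname{sn}(At/\hbar),
\]
with modulus $B/A$. So the intensities need not converge at a fixed time,
and an average in $t$ is necessary. Only the conserved densities
$|q_1|^2+|q_3|^2$ and $|q_2|^2+|q_3|^2$ can be expected to converge at
every time. Outside such triangles the waves issuing from the jumps of the
data interact with these oscillations and with each other.

\subsection{Short survey of results on semiclassical limits}
Lax and Levermore \cite{LL} described the weak zero-dispersion limit of the
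KdV equation for all times by an equilibrium problem on an interval. Their
method writes a determinant as a sum of positive terms. It has been adapted
to other equations, among them the odd flows of the focusing nonlinear
Schr\"odinger (NLS) hierarchy \cite{EJLM} and, recently, the intermediate
long wave equation \cite{Mi}.

Without such positivity the contours of the problem move into the complex
plane. For the focusing NLS equation, Kamvissis, McLaughlin and Miller
\cite{KMM} developed a steepest descent analysis and related the contours
to a max-min problem, which was studied in \cite{KR}. See also \cite{TVZ},
and \cite{LM} for the second caustic. For a rectangular packet, Jenkins and
McLaughlin \cite{JM} obtained pointwise asymptotics in an initial time
range, and the preprint \cite{Ka} approaches later times through the
max-min problem. The Lax pairs in these works on NLS are $2\times2$.

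The system \eqref{twri} was integrated by Zakharov and Manakov \cite{ZM}
and by Kaup \cite{Kaup}, who described the outcome of collisions as
$t\to\infty$ for fixed $\hbar$. Its semiclassical limit was taken up by
Buckingham, Jenkins and Miller \cite{BJM}, whose paper is the closest
earlier work. They replaced separated packets by reflectionless
approximations, called soliton ensembles. Their plots show quiescent,
slowly varying and rapidly oscillating regions after the collision. We
know of no theorem that gives a limit through the collision, either for
ensembles or for exact solutions.

\subsection{Global lenses and the ordering of branches}
Our method is related to the work of Aptekarev, Kuijlaars and Van Assche
\cite{AKV} on Hermite-Pad\'e approximants. Two of its ideas have counterparts here.

The first is the \textit{global opening of a lens}. In part of the plane
two columns of their $3\times3$ Riemann-Hilbert solution are proportional
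to leading order, so that one branch of the asymptotics is hidden. They
recover it from the combination $R^{(2)}-(w_2/w_1)R^{(1)}$ of the functions
of the second kind, whose coefficient comes from the data of the problem.

The second idea \cite[Section 3.2]{AKV}, which goes back to Nuttall
\cite{Nu}, is to \textit{order the growth rates by size} at each point. The
three rates add up to zero and the extreme ones are super- and subharmonic.
This yields equilibrium relations that do not depend on how the sheets were
glued.

In \cite{AKV} the lens is drawn after the geometry has been classified. For
\eqref{twri} we have no classification, and there are infinitely many
possible lenses. Our construction can be viewed as opening all of them at once. We take every
combination of the columns of the Jost matrix with coefficients in a ring
generated by the scattering data, and we record its growth rate. At each
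point we then look for three independent combinations with the least total
rate. The main step is to show that this least total, suitably normalized,
is subharmonic, although it is an infimum. The maximum principle forces it
to vanish, and this determines all the rates.

\subsection{Main results, structure and tools}
The main result is Theorem~\ref{thm:weak}: for all step data the three
intensities converge weakly in $\R^2$, and the two conserved densities
converge weakly at every time. Section~\ref{sec:2} contains the statements.
Section~\ref{sec:3} treats the geometry and the extremal problem, and
Section~\ref{sec:4} the limit $\hbar\to0$.

Several tools come from elsewhere. The linear algebra of ultrametric norms
goes back to Goldman and Iwahori \cite{GI}; relative volumes of such norms
are developed in \cite{BE}. They describe WKB exponents in \cite{KNPS}.
Envelopes of subharmonic families of Banach norms are studied in \cite{CS}.
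In dimension two, Lemma~\ref{lem:vol} is a form of a lemma of Eremenko and
Sodin \cite{ES}. Our proof of it uses the sup-convolution from the theory
of viscosity solutions \cite{CIL}. The passage to large spaces of monomials
in Subsection~\ref{sec:det} is the device that Steinmetz \cite{St} used for
moving targets in Nevanlinna theory.

\section{Definitions and statements of the results}\label{sec:2}
\subsection{Class of solutions and the scattering matrix}
It costs nothing to treat the $n$-wave system. Let $C=\diag(c_a)$ and
$D=\diag(d_a)$ be real $n\times n$ matrices of trace zero, with
$c_1>\dots>c_n$, and put $v_{ab}=(d_a-d_b)/(c_a-c_b)$. The unknown $Q(x,t)$
is skew-Hermitian with zero diagonal and satisfies
\begin{equation}\label{nwave}
 \hbar(\partial_t+v_{ab}\partial_x)Q_{ab}
 =\sum_{e\ne a,b}(v_{eb}-v_{ae})Q_{ae}Q_{eb}.
\end{equation}
With $P_{ab}=v_{ab}Q_{ab}$, this is the compatibility condition for
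\begin{equation}\label{lax}
 \hbar\Psi_x=(-i\lambda C+Q)\Psi,\qquad \hbar\Psi_t=(i\lambda D-P)\Psi .
\end{equation}
For $1\le k<n$ we define
\begin{equation}\label{rho}
 \rho_k=\sum_{a\le k<b}\frac{|Q_{ab}|^2}{c_a-c_b},\qquad
 j_k=\sum_{a\le k<b}\frac{v_{ab}|Q_{ab}|^2}{c_a-c_b},\qquad
 m_k=\int_{-\infty}^x\rho_k\,dx',
\end{equation}
and $M_k=\int_\R\rho_k\,dx$. We set $m_0=M_0=m_n=0$.

To obtain \eqref{twri}, let $n=3$, $\sigma_1=v_3-v_2$, $\sigma_2=v_1-v_3$,
$\sigma=\sigma_1+\sigma_2$, and take $c_k-c_{k+1}=\sigma_k$ and
$d_k-d_{k+1}=\sigma_kv_k$ for $k=1,2$. Then
\[
 q_1=\sqrt{\sigma_2\sigma}\,Q_{12},\qquad q_2=\sqrt{\sigma_1\sigma}\,Q_{23},
 \qquad q_3=\sqrt{\sigma_1\sigma_2}\,Q_{13}
\]
turns \eqref{nwave} into \eqref{twri}, and
$\sigma_1\sigma_2\sigma\rho_k=|q_k|^2+|q_3|^2$.

Put $\theta_a=\lambda(c_ax-d_at)$, so that $\sum_a\theta_a=0$. If
$Q(\cdot,t)$ has compact support, the \textit{Jost matrices}
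$\Phi_\pm(x,t;\lambda)$ are the solutions of the first equation in
\eqref{lax} that equal $\diag(e^{-i\theta_a/\hbar})$ for large $\pm x$.
They are entire in $\lambda$ and have determinant one. The
\textit{scattering matrix} $S_\hbar(\lambda)$ is defined by
$\Phi_-=\Phi_+S_\hbar$. We suppress the dependence of $Q$, $\Phi_\pm$ and
$m_k$ on $\hbar$.

\begin{proposition}\label{prop:wp}
For data in $L^2$, the system \eqref{nwave} has a unique global solution
with $(\partial_t+v_{ab}\partial_x)Q_{ab}\in L^1_\loc(\R;L^2)$. The speed
of propagation is at most $\max|v_{ab}|$, and $\partial_tm_k=-j_k$. The
numbers $M_k$ do not depend on $t$. For compactly supported data the same
holds for $S_\hbar$.
\end{proposition}
The proof is in Subsection~\ref{sec:3.1}.

\subsection{Geometry of the problem}
Fix step data, equal to $Q^{(j)}$ on $(x_{j-1},x_j)$ for $j=1,\dots,L$ and
zero elsewhere. Put $\ell_j=x_j-x_{j-1}>0$. For large $\lambda$ the matrix
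$-i\lambda C+Q^{(j)}$ has $n$ distinct eigenvalues
\begin{equation}\label{xi}
 \xi_{j,a}(\lambda)=-i\lambda c_a+\frac1{i\lambda}\sum_{b\ne a}
 \frac{|Q^{(j)}_{ab}|^2}{c_a-c_b}+O(\lambda^{-2}).
\end{equation}
Let $\RS$ be the compact Riemann surface of the field generated over
$\C(\lambda)$ by all the $\xi_{j,a}$. We regard $\lambda$ as a function on
$\RS$, and we write $\RS_+$ for the part of $\RS$ over the open upper
half-plane $\C_+$. The $\xi_{j,a}$ are holomorphic where $\lambda$ is
finite, and the corresponding spectral projections $\Pi_{j,a}$ are
meromorphic on $\RS$. We introduce
\begin{itemize}
\item the countable field $\F$ generated over $\mathbb Q$ by the entries of
 the $\Pi_{j,a}$;
\item the additive group $\HH$ generated by the functions $\ell_j\xi_{j,a}$,
 $i\lambda c_ax_0$ and $i\lambda c_ax_L$, which is free abelian of finite
 rank;
\item the group ring $\A$ of finite formal sums
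 $f=\sum_{h\in\HH}\varphi_he^h$ with $\varphi_h\in\F$, and its field of
 fractions $\K$.
\end{itemize}
Each $f\in\A$ gives a meromorphic function $f_\hbar$ and a continuous
subharmonic function $g(f)$ on $\RS\setminus\{\lambda=\infty\}$:
\[
 f_\hbar=\sum_h\varphi_he^{h/\hbar},\qquad
 g(f)=\max\{\Re h:\ \varphi_h\neq0\},\qquad g(0)=-\infty.
\]
For a vector $s=(f_1,\dots,f_n)$ we put $g(s)=\max_ag(f_a)$. The scattering
matrix $S_\hbar$ is the function attached in this way to
\[
 S=e^{i\lambda x_LC}\Bigl(\sum_ae^{\ell_L\xi_{L,a}}\Pi_{L,a}\Bigr)\cdots
 \Bigl(\sum_ae^{\ell_1\xi_{1,a}}\Pi_{1,a}\Bigr)e^{-i\lambda x_0C}
 \in SL_n(\A).
\]
Let $\Delta_k\in\A$ be the upper left $k\times k$ minor of $S$, with
$\Delta_0=1$.

We identify $e_1\wedge\dots\wedge e_n$ with $1$. For $X\in\Lambda^a$ and
$Y\in\Lambda^{n-a+1}$ the vector $X\vee Y$ is defined by
$l(X\vee Y)=(\iota_lX)\wedge Y$ for all linear forms $l$, where $\iota_l$
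is contraction. This operation commutes with the action of $SL_n$, and over
$\C$ it satisfies $\|X\vee Y\|\le\|X\|\,\|Y\|$ in the Euclidean norms. Put
\begin{equation}\label{sa}
 s_a=(e_1\wedge\dots\wedge e_a)\vee S^{-1}(e_a\wedge\dots\wedge e_n)
 \in\A^n,\qquad a=1,\dots,n.
\end{equation}
The vector $s_a$ lies in the span of $e_1,\dots,e_a$, and its $a$th
component is $\pm\Delta_{a-1}$. Hence
\begin{equation}\label{dets}
 s_1\wedge\dots\wedge s_n=\pm\Delta_1\cdots\Delta_{n-1}.
\end{equation}
For $n=3$ these vectors are, up to sign, $e_1$, $S_{12}e_1-S_{11}e_2$ and
$S^{-1}e_3$.

To read off the behavior of a function $w$ at infinity in $\C_+$ we use
\begin{equation}\label{IR}
 I_R(w)=\frac1R\int_R^{2R}\frac{2r}{\pi}\int_0^\pi
 w(re^{i\vartheta})\sin\vartheta\,d\vartheta\,dr .
\end{equation}
It is normalized by $I_R(\Im\lambda/|\lambda|^2)=1$.

\begin{proposition}\label{prop:geo}\
\begin{enumerate}
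\item For $f\in\A\setminus\{0\}$ we have $\hbar\log|f_\hbar|\to g(f)$ in
 $L^1_\loc$ as $\hbar\to0$. At every point $g(ff')=g(f)+g(f')$, so $g$
 extends to $\K$.
\item The function $\alpha_k^*=-g(\Delta_k)$ is finite and depends only on
 $\lambda$. It satisfies $\alpha_k^*=O(1/|\lambda|)$ as $\lambda\to\infty$
 in $\C_+$, and $I_R(\alpha_k^*)=M_k+O(1/R)$.
\end{enumerate}
\end{proposition}
The proof is in Subsection~\ref{sec:3.2}.

\subsection{The extremal problem}
\begin{definition}\label{def:adm}
A \textit{subharmonic norm} $\nu$ assigns to each $s\in\A^n\setminus\{0\}$
a subharmonic function $\nu(s)$ on $\RS_+$ in such a way that, with
$\nu(0)=-\infty$,
\begin{enumerate}
\item[(a)] $\nu(s+s')\le\max(\nu(s),\nu(s'))$;
\item[(b)] $\nu(fs)=g(f)+\nu(s)$ for $f\in\A$;
\item[(c)] $|\nu(s)-g(s)|\le K(1+|\lambda|)\Im\lambda$ for $s\ne0$, with a
 constant $K$ that does not depend on $s$.
\end{enumerate}
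It is \textit{admissible} for $(x,t)$ if also
\begin{enumerate}
\item[(d)] $\nu(s_a)\le\Im\theta_a$ for $a=1,\dots,n$.
\end{enumerate}
\end{definition}

The \textit{determinant} of $\nu$ is the function on $\RS_+$ given by
\begin{equation}\label{detnu}
 \det\nu=\inf\Bigl(\sum_{i=1}^n\nu(t_i)-g(t_1\wedge\dots\wedge t_n)\Bigr),
\end{equation}
where the infimum is taken at each point over all linearly independent
$t_1,\dots,t_n\in\A^n$. A choice of the $t_i$ corresponds to a choice of
global lenses.

\begin{proposition}\label{prop:det}
The determinant of a subharmonic norm is subharmonic. If $\nu$ is
admissible, then $\det\nu\le0$.
\end{proposition}
This is proved in Subsection~\ref{sec:det}.

\begin{theorem}\label{thm:ext}
For each $(x,t)\in\R^2$ there is a largest admissible norm $\nu^*$. It is
the only admissible norm that satisfies the equilibrium relation
$\det\nu\equiv0$.
\end{theorem}

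\subsection{Asymptotics of the Jost matrix and weak limits}
\begin{theorem}\label{thm:jost}
For each $(x,t)\in\R^2$ and $s\in\A^n\setminus\{0\}$,
\[
 \hbar\log\|\Phi_-(x,t;\lambda)s_\hbar\|\to\nu^*(s)
 \qquad\text{in }L^1_\loc(\RS_+)\text{ as }\hbar\to0 .
\]
\end{theorem}
Theorems~\ref{thm:ext} and \ref{thm:jost} are proved in
Subsection~\ref{sec:4.2}.

The vector $(s_a)_\hbar$ is an entire function of $\lambda$. So
$U_a^*=\Im\theta_a-\nu^*(s_a)$ is a nonnegative superharmonic function of
$\lambda\in\C_+$. We put
\begin{equation}\label{mstar}
 p_a^*(x,t)=\lim_{R\to\infty}I_R(U_a^*),\qquad
 m_k^*=\sum_{a=1}^k(p_a^*-M_{a-1}).
\end{equation}

\begin{theorem}\label{thm:weak}
Let the initial data be step functions. Then the limits in \eqref{mstar}
exist and are finite, and the following holds as $\hbar\to0$.
\begin{enumerate}
\item For every $t\in\R$ we have $m_k(\cdot,t)\to m_k^*(\cdot,t)$ in
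 $L^1_\loc(\R)$, and $\rho_k(\cdot,t)\to\partial_xm_k^*(\cdot,t)$ weakly
 as measures.
\item The fluxes $j_k$ converge to $-\partial_tm_k^*$ in
 $\mathcal D'(\R^2)$.
\item For the three-wave equations \eqref{twri},
\[
\begin{aligned}
 |q_1|^2&\to-\sigma_1\sigma\,(\partial_t+v_3\partial_x)m_1^*,\\
 |q_2|^2&\to\sigma_2\sigma\,(\partial_t+v_3\partial_x)m_2^*,\\
 |q_3|^2&\to\sigma_1\sigma\,(\partial_t+v_1\partial_x)m_1^*
\end{aligned}
\]
 as measures on $\R^2$, against continuous functions of compact support.
\end{enumerate}
\end{theorem}

By Subsection~\ref{sec:ex}, the convergence in part 3 cannot be improved to
convergence at each time. The theorem also gives a result on long times.

\begin{corollary}\label{cor}
The intensities converge weakly for all piecewise constant data whose jumps
form a discrete set. In particular, let $q$ solve \eqref{twri} with
$\hbar=1$ and with arbitrary constant states on $x<0$ and on $x>0$. Then
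$|q_j(Tx,Tt)|^2$ converges weakly as $T\to\infty$.
\end{corollary}
Theorem~\ref{thm:weak} and its corollary are proved in
Subsection~\ref{sec:4.3}.

\subsection{The Manakov system}
The method does not require the phases $\theta_a$ to be linear in
$\lambda$. Consider the focusing Manakov system \cite{Ma}
\begin{equation}\label{man}
 i\hbar\psi_t+\tfrac12\hbar^2\psi_{xx}+\|\psi\|^2\psi=0,
 \qquad\psi(x,t)\in\C^{n-1},\quad n\ge2.
\end{equation}

\begin{theorem}\label{thm:man}
Let $\psi$ be the global $L^2$ solution of \eqref{man} whose initial datum
is a fixed step function. Then, for every $t\in\R$, the density
$\|\psi(\cdot,t)\|^2$ converges in $\mathcal D'(\R)$ as $\hbar\to0$. The
limit is $2\partial_xp_1^*$, where $p_1^*$ is defined by \eqref{mstar} with
the data \eqref{mandata} below.
\end{theorem}
The proof is in Subsection~\ref{sec:4.4}.

\section{Proof of the geometrical results and of the extremal
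properties}\label{sec:3}
We use two standard facts about subharmonic functions \cite[Section
3.2]{Ho}. A sequence of them on a domain that is locally uniformly bounded
above either tends to $-\infty$ locally uniformly, or has a subsequence
that converges in $L^1_\loc$ to a subharmonic function. An inequality
between two subharmonic functions that holds almost everywhere holds
everywhere.

\subsection{Proof of Proposition~\ref{prop:wp}}\label{sec:3.1}
We use the bilinear estimate for transversal waves, as in Tartar
\cite{Ta}. Put
\[
 \|Q\|_T=\sum_{a\ne b}\Bigl(\|Q_{ab}(\cdot,0)\|_{L^2}
 +\int_0^T\|(\partial_t+v_{ab}\partial_x)Q_{ab}\|_{L^2}\,dt\Bigr).
\]
Integration along characteristics gives
$|Q_{ab}(x,t)|\le F_{ab}(x-v_{ab}t)$ for $0\le t\le T$, with
$\|F_{ab}\|_{L^2}\le\|Q\|_T$. For $v\ne v'$ we have
\[
 \|F(x-vt)F'(x-v't)\|_{L^2(\R^2)}=|v-v'|^{-1/2}\|F\|_{L^2}\|F'\|_{L^2},
\]
and the coefficient in \eqref{nwave} vanishes when $v_{ae}=v_{eb}$. So the
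right side of \eqref{nwave} is $O(T^{1/2}\|Q\|_T^2)$ in $L^1([0,T];L^2)$.
The contraction principle gives existence, uniqueness and continuous
dependence for $T$ of order $\hbar^2\|Q(\cdot,0)\|_{L^2}^{-2}$. The same
estimate on a trapezoid bounds the speed of propagation. Applied to the
$x$-derivatives, it shows that data in $C_c^\infty$ give smooth solutions.

For fixed $a$, the number $(v_{eb}-v_{ae})/(c_a-c_b)$ is symmetric in $b$
and $e$, while $\Re(Q_{ae}Q_{eb}Q_{ba})$ is antisymmetric. Hence
$\sum_b|Q_{ab}|^2/(c_a-c_b)$ is a conserved density of smooth solutions,
with flux $\sum_bv_{ab}|Q_{ab}|^2/(c_a-c_b)$. Summing over $a\le k$ gives
$\partial_t\rho_k+\partial_xj_k=0$. This passes to $L^2$ solutions by
continuity. It bounds the $L^2$ norm, so the solution is global. Negative
times are treated in the same way.

For smooth solutions with compact support in $x$, the Jost matrices solve
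both equations in \eqref{lax}, so $S_\hbar$ is constant in time. For
compactly supported $L^2$ data this follows by approximation, since the
Jost matrices depend continuously on a potential in $L^1$. \qed

\subsection{Proof of Proposition~\ref{prop:geo}}\label{sec:3.2}
By \eqref{xi}, every $h\in\HH$ has an expansion $i\beta\lambda+O(1/\lambda)$
with real $\beta$ and no constant term. If $\Re h$ vanishes on an open set,
then $h$ is constant, and so $h=0$. Therefore one term of $f_\hbar$
dominates at almost every point, and $\hbar\log|f_\hbar|\to g(f)$ almost
everywhere. Locally there is a holomorphic $p\not\equiv0$ that cancels the
poles of the coefficients of $f$. The functions $\hbar\log|pf_\hbar|$ are
subharmonic and locally uniformly bounded above, while
$\hbar\log|p|\to0$ in $L^1_\loc$. This gives convergence in $L^1_\loc$. The
identity $g(ff')=g(f)+g(f')$ follows almost everywhere, and then everywhere
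by continuity.

For part 2, expand the $k$th exterior power of the product that defines
$S$. We find that $\Delta_k$ is a sum over sequences $(I_1,\dots,I_L)$ of
$k$-element subsets of $\{1,\dots,n\}$, with exponents
\[
 \sum_{j=1}^L\ell_j\Bigl(\sum_{a\in I_j}\xi_{j,a}
 +i\lambda(c_1+\dots+c_k)\Bigr).
\]
If all $I_j$ equal $\{1,\dots,k\}$, then by \eqref{xi} the exponent is
$h_k=M_k/(i\lambda)+O(\lambda^{-2})$. Its coefficient tends to $1$ at
infinity, since $\Pi_{j,a}$ tends to the $a$th coordinate projection. Every
other exponent is $i\beta\lambda+O(1/\lambda)$ with $\beta>0$, and so
differs from $h_k$. Thus $\Delta_k\ne0$. Since $(\Delta_k)_\hbar$ is a
function of $\lambda$, part 1 shows that $\alpha_k^*$ is one too. For large
$\lambda\in\C_+$ we obtain $\alpha_k^*=O(1/|\lambda|)$ and, with a suitable
constant $K$,
\[
 \alpha_k^*=-\Re h_k=M_k\frac{\Im\lambda}{|\lambda|^2}+O(|\lambda|^{-2})
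 \qquad\text{if }\Im\lambda\ge K/|\lambda| .
\]
Inserting this into \eqref{IR} gives $I_R(\alpha_k^*)=M_k+O(1/R)$. \qed

\subsection{Norms at a fixed point}
Fix a point of $\RS_+$. In this subsection a \textit{norm} is a real
function $\nu$ on $\K^n\setminus\{0\}$ that satisfies (a) and (b) and for
which $\nu-g$ is bounded. A subharmonic norm gives one at each point, by
clearing denominators. A basis $t_1,\dots,t_n$ is
\textit{$\varepsilon$-orthogonal} for $\nu$ if
\[
 \nu\Bigl(\sum_if_it_i\Bigr)\ge\max_i\bigl(g(f_i)+\nu(t_i)\bigr)-\varepsilon
 \qquad\text{for all }f_i\in\K .
\]
The next lemma is standard \cite{GI,BE}. We include the proof because $\K$
is not complete and its group of values may be dense.

\begin{lemma}\label{lem:lin}
Let $\nu$ and $\nu'$ be norms and let $\varepsilon>0$.
\begin{enumerate}
\item They have a common $\varepsilon$-orthogonal basis in $\A^n$.
\item If $(t_i)$ is $\varepsilon$-orthogonal for $\nu$, then
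\[
 0\le\sum_i\nu(t_i)-g(t_1\wedge\dots\wedge t_n)-\det\nu\le n\varepsilon .
\]
 In particular $\det g=0$.
\item If $\nu\le\nu'$ and $\det\nu'\le\det\nu$, then $\nu=\nu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $W$ be a subspace and $t\notin W$. Some linear form vanishes on $W$
and equals $1$ at $t$, so $g$, and hence $\nu$, is bounded below on $t+W$.
Choose $t'\in t+W$ with $\nu(t')$ within $\varepsilon$ of the infimum. Then
$\nu(ft'+w)\ge g(f)+\nu(t')-\varepsilon$ for $w\in W$, and (a) gives
$\nu(ft'+w)\ge\nu(w)-\varepsilon$ as well. Iterating with a smaller
$\varepsilon$, we extend any vector $t\neq0$ to an $\varepsilon$-orthogonal
basis. The first coordinate in this basis is a linear form $l$ with
\[
 l(t)=1,\qquad g(l(s))+\nu(t)\le\nu(s)+\varepsilon\quad\text{for all }s .
\]
Now choose $t$ with $\nu(t)-\nu'(t)\ge\sup(\nu-\nu')-\varepsilon$. Then
$g(l(s))+\nu'(t)\le\nu'(s)+2\varepsilon$. By (a), the splitting
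$\K t\oplus\ker l$ is $2\varepsilon$-orthogonal for both norms. Repeat the
argument in $\ker l$. The total error is at most $2n\varepsilon$, and
$\varepsilon$ is arbitrary. Clearing denominators does not affect
orthogonality.

2. If $t'_j=\sum_if_{ij}t_i$ is another basis, then
$g(f_{ij})\le\nu(t_j')-\nu(t_i)+\varepsilon$. Expanding the determinant, we
get $g(\det(f_{ij}))\le\sum\nu(t'_j)-\sum\nu(t_i)+n\varepsilon$. This is
the upper bound. The lower bound is the definition \eqref{detnu}.

3. In a common $\varepsilon$-orthogonal basis the numbers
$\nu'(t_i)-\nu(t_i)$ are nonnegative, and by part 2 their sum is at most
$n\varepsilon$. Hence $\nu'\le\nu+(n+1)\varepsilon$.
\end{proof}

\subsection{The sum of the ordered growth rates}
Let $V$ be a vector space of finite dimension $d$ over $\F$. A real
function $\nu$ on $V\setminus\{0\}$ is a \textit{filtration} if it
satisfies (a) and is invariant under multiplication by nonzero scalars. The
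sets $\{\nu\le c\}\cup\{0\}$ are then subspaces. Let
$\gamma_1\le\dots\le\gamma_d$ be the levels at which their dimension jumps,
counted with multiplicity. We put
\[
 \vol(\nu|V)=\gamma_1+\dots+\gamma_d
 =\min_{\text{bases }(t_i)}\sum_i\nu(t_i).
\]
The minimum is attained at the bases adapted to these subspaces, and any
two filtrations have a common adapted basis. If $V'\subset V$ is a
subspace, then counting dimensions shows that $\vol(\nu|V)$ is the sum of
$\vol(\nu|V')$ and the volume of the quotient filtration on $V/V'$.

\begin{lemma}\label{lem:vol}
Let $\nu_z$ be a filtration of $V$ for each $z$ in a disc. Suppose that the
functions $z\mapsto\nu_z(s)$, $s\ne0$, are subharmonic and uniformly
bounded. Then $\vol(\nu_z|V)$ is subharmonic.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ put
\[
 \nu^\varepsilon_z(s)=\sup_w\Bigl(\nu_w(s)-\frac{|w-z|^2}{2\varepsilon}\Bigr),
\]
where $w$ runs over the disc. This is again a filtration. The function
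$\nu^\varepsilon_z(s)+|z|^2/(2\varepsilon)$ is a supremum of affine
functions of $z$, so it is convex and continuous. Only points with
$|w-z|=O(\sqrt\varepsilon)$ matter, uniformly in $s$. So on any smaller
disc, for small $\varepsilon$, the function $\nu^\varepsilon(s)$ is a
continuous supremum of subharmonic functions of the form
$\nu_{z+w}(s)-|w|^2/(2\varepsilon)$, and it is subharmonic. As
$\varepsilon\downarrow0$ it decreases to $\nu(s)$, by upper semicontinuity.
Thus $\vol(\nu^\varepsilon|V)$ decreases to $\vol(\nu|V)$, and it suffices
to prove the lemma for $\nu^\varepsilon$.

For a basis $b=(t_i)$ put
\[
 F_b(z)=\sum_i\nu_z^\varepsilon(t_i)+\frac{d|z|^2}{2\varepsilon},\qquad
 F(z)=\min_bF_b(z)=\vol(\nu_z^\varepsilon|V)+\frac{d|z|^2}{2\varepsilon}.
\]
Each $F_b$ is convex and satisfies $\Delta F_b\ge2d/\varepsilon$. The
minimum $F$ is convex too. Indeed, given $z_0$ and $z_1$, take a basis $b$
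adapted to the filtrations at both points. Then $F=F_b$ at $z_0$ and $z_1$,
and $F\le F_b$ on the segment between them.

The Hessian of a convex function is a nonnegative matrix measure. By
Alexandrov's theorem the function has a second order Taylor expansion
almost everywhere, and the Hessian in this expansion is the density of the
absolutely continuous part of that measure \cite[Chapter 6]{EG}. Since $\F$
is countable, countably many closed sets $\{F=F_b\}$ cover the disc. Almost
every point is a density point of one of them and a point where $F$ and
that $F_b$ have Taylor expansions. The two expansions then coincide. So the
absolutely continuous part of $\Delta F$ is at least $2d/\varepsilon$, and
the singular part is nonnegative. Hence
$\Delta\vol(\nu^\varepsilon|V)\ge0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}}\label{sec:det}
Fix a basis of $\HH$, and let $B_N\subset\HH$ consist of the elements whose
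coordinates lie in $[-N,N]$. Let $V_N\subset\A^n$ be the span over $\F$ of
the vectors $e^he_a$ with $h\in B_N$ and $1\le a\le n$. This basis is
adapted to $g$, and $B_N=-B_N$. Therefore
\[
 \vol(g|V_N)=n\sum_{h\in B_N}\Re h=0 .
\]
By Lemma~\ref{lem:vol}, applied in local coordinates, the functions
$D_N=\vol(\nu|V_N)/|B_N|$ are subharmonic on $\RS_+$. By (c) they are
locally uniformly bounded. We claim that
\begin{equation}\label{DN}
 D_N\to\det\nu\qquad\text{at every point of }\RS_+ .
\end{equation}

Fix the point, and let $K_0$ bound $|\nu-g|$ there. Let
$t_1,\dots,t_n\in\A^n$ be $\varepsilon$-orthogonal for both $\nu$ and $g$.
Let $B_N'$ be the set of $h\in B_N$ with $e^ht_i\in V_N$ for all $i$. Then
$|B_N'|/|B_N|\to1$. The vectors $e^ht_i$ with $h\in B'_N$ form a basis over
$\F$ of a subspace $V_N'\subset V_N$. On $V_N'$, each of $\nu$ and $g$ is
within $\varepsilon$ of the filtration that has this basis as an adapted
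basis and takes the same values on it. With Lemma~\ref{lem:lin}, part 2,
this gives
\[
\begin{aligned}
 \vol(\nu|V_N')-\vol(g|V_N')
 &=|B_N'|\Bigl(\sum_i\bigl(\nu(t_i)-g(t_i)\bigr)+O(n\varepsilon)\Bigr)\\
 &=|B_N'|\bigl(\det\nu+O(n\varepsilon)\bigr),
\end{aligned}
\]
with absolute constants. The two quotient filtrations on $V_N/V_N'$ differ
by at most $K_0$, so their volumes differ by at most
$nK_0(|B_N|-|B_N'|)$. Letting $N\to\infty$ and then $\varepsilon\to0$
proves \eqref{DN}.

By \eqref{DN} and dominated convergence, $\det\nu$ has the sub-mean value
property. By \eqref{detnu} it is an infimum of upper semicontinuous
functions. So it is subharmonic.

Now let $\nu$ be admissible. Taking $t_a=e_a$ in \eqref{detnu} gives
$\det\nu\le nK(1+|\lambda|)\Im\lambda$, which tends to zero over the real
axis. Taking $t_a=s_a$ and using (d), \eqref{dets} and
Proposition~\ref{prop:geo} gives
\[
 \det\nu\le\sum_a\Im\theta_a+\sum_{k=1}^{n-1}\alpha_k^*=O(1/|\lambda|)
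 \qquad\text{as }\lambda\to\infty .
\]
The maximum principle on each component of $\RS_+$ yields $\det\nu\le0$.
\qed

\section{Asymptotic analysis of the Jost solutions}\label{sec:4}
\subsection{Estimates at fixed $\hbar$}\label{sec:4.1}
Fix $\hbar$ and $t$, and let $\lambda\in\C_+$. For $0\le k\le n$ put
\[
\begin{aligned}
 w_k^-&=e^{i(\theta_1+\dots+\theta_k)/\hbar}\,
   \Phi_-(e_1\wedge\dots\wedge e_k),\\
 w_k^+&=e^{i(\theta_{k+1}+\dots+\theta_n)/\hbar}\,
   \Phi_+(e_{k+1}\wedge\dots\wedge e_n).
\end{aligned}
\]
Then $w_k^-\wedge w_k^+=(\Delta_k)_\hbar$. We define
\[
 u_k^\pm=-\hbar\log\|w_k^\pm\|,\qquad
 \alpha_k=-\hbar\log|(\Delta_k)_\hbar|,\qquad
 \delta_k=\alpha_k-u_k^--u_k^+\ge0 .
\]
The functions $u_k^\pm$ are superharmonic in $\lambda$. They vanish for
$k=0$ and $k=n$. The function $\alpha_k$ does not depend on $x$.

\begin{lemma}\label{lem:carl}
If $w\ge0$ is superharmonic in $\C_+$, then $I_R(w)$ is nondecreasing in
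$R$, and $I_R(w)\le\liminf_{\kappa\to+\infty}\kappa\,w(i\kappa)$.
\end{lemma}

\begin{proof}
This is a form of Carleman's formula. By the Riesz and Herglotz
representations, $w$ is an integral with respect to positive measures of
the kernels
\[
 \Im\lambda,\qquad\frac{\Im\lambda}{|\lambda-y|^2}\quad(y\in\R),\qquad
 \log\Bigl|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\Bigr|\quad(\zeta\in\C_+).
\]
Their Fourier series show that the mean
$\frac{2r}\pi\int_0^\pi(\cdot)\sin\vartheta\,d\vartheta$ takes the values
\[
 r^2,\qquad\min(1,r^2/y^2),\qquad2\Im\zeta\,\min(1,r^2/|\zeta|^2).
\]
These are nondecreasing in $r$. They are bounded by the limits $\infty$,
$1$ and $2\Im\zeta$ of $\kappa$ times the kernel at $\lambda=i\kappa$.
Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}\label{lem:mass}
Let $1\le k<n$ and $\gamma=c_k-c_{k+1}$. Then $u_k^\pm\ge0$, and
\begin{equation}\label{carl}
 I_R(u_k^-)\le m_k(x,t),\qquad I_R(u_k^+)\le M_k-m_k(x,t).
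\end{equation}
For every bounded interval $J$,
\begin{equation}\label{delta}
 \int_J\delta_k\,dx\le\hbar|J|
 +\min\Bigl(|J|\alpha_k,\ \frac{8\alpha_k^2}{\gamma\Im\lambda}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w_k^-$ and $E=e_1\wedge\dots\wedge e_k$, and decompose
$w=w_0E+w_\perp$ with $w_\perp\perp E$. We have
\[
 \hbar w_x=(i\lambda G+\widehat Q)w,\qquad w\to E\quad\text{as }x\to-\infty.
\]
Here $\widehat Q$ is the action of $Q$ on $\Lambda^k\C^n$ as a derivation.
It is skew-Hermitian and $\langle\widehat QE,E\rangle=0$. The matrix $G$ is
diagonal, with $GE=0$ and $G\ge\gamma$ on $E^\perp$. Consequently
\begin{equation}\label{mono}
 \partial_xu_k^-=\Im\lambda\,\frac{\langle Gw,w\rangle}{\|w\|^2}
 \ge\gamma\Im\lambda\,\frac{\|w_\perp\|^2}{\|w\|^2}.
\end{equation}
So $u_k^-\ge0$ and $\|w\|\le1$. The same statements hold for $u_k^+$ with
the direction of $x$ reversed. In particular $u_k^\pm\le\alpha_k$ and
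$\delta_k\le\alpha_k$.

Let $\lambda=i\kappa$ with $\kappa\to+\infty$. Duhamel's formula reads
\[
 w_\perp(x)=\frac1\hbar\int_{-\infty}^xe^{-\kappa G(x-x')/\hbar}
 (\widehat Qw)_\perp(x')\,dx' .
\]
Since $Q\in L^2$, it shows that $w_\perp\to0$ uniformly in $x$. Since
$Q\in L^1$ and $\hbar\partial_xw_0=\langle\widehat Qw_\perp,E\rangle$, also
$w_0\to1$ uniformly. Thus $\widehat Qw\to\widehat QE$ in $L^2$. The kernel
in Duhamel's formula, multiplied by $\kappa G$, is an approximate identity,
so $\kappa w_\perp\to G^{-1}\widehat QE$ in $L^2$. Now \eqref{mono} gives
\[
 \kappa\,u_k^-(i\kappa)\to\int_{-\infty}^x
 \langle G^{-1}\widehat QE,\widehat QE\rangle\,dx'=m_k(x,t).
\]
In the same way $\kappa\,u_k^+(i\kappa)\to M_k-m_k(x,t)$, and \eqref{carl}
follows from Lemma~\ref{lem:carl}.

By \eqref{mono}, the set of $x$ where $\|w_\perp\|^2>\frac14\|w\|^2$ has
measure at most $4\alpha_k/(\gamma\Im\lambda)$. The same bound holds for
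the corresponding set for $w_k^+$. Outside these two sets
\[
 |w_k^-\wedge w_k^+|\ge\bigl(\tfrac34-\tfrac14\bigr)\|w_k^-\|\,\|w_k^+\|,
\]
so that $\delta_k\le\hbar\log2$. On these sets we use
$\delta_k\le\alpha_k$. This proves \eqref{delta}.
\end{proof}

Put $U_a=\Im\theta_a-\hbar\log\|\Phi_-(s_a)_\hbar\|$. By \eqref{sa} and
$\Phi_+=\Phi_-S_\hbar^{-1}$ we have
\[
 e^{i\theta_a/\hbar}\Phi_-(s_a)_\hbar=w_a^-\vee w_{a-1}^+ .
\]
Hence $U_a\ge u_a^-+u_{a-1}^+\ge0$. On the other hand, Hadamard's
inequality and \eqref{dets} give $\sum_aU_a\le\sum_k\alpha_k$. Together
these inequalities yield
\begin{equation}\label{sand}
 0\le U_a\le\sum_{k=1}^{n-1}\alpha_k,\qquad
 0\le U_a-u_a^--u_{a-1}^+\le\sum_{k=1}^{n-1}\delta_k .
\end{equation}

\subsection{Proof of Theorems~\ref{thm:ext} and \ref{thm:jost}}
\label{sec:4.2}
Fix $(x,t)$ and write $\Phi=\Phi_-(x,t;\cdot)$. We use only the following
properties, for $\lambda\in\C_+$:
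\begin{equation}\label{three}
\begin{gathered}
 \Phi\text{ is holomorphic},\qquad\det\Phi=1,\\
 \hbar\log\|\Phi^{\pm1}\|\le K(1+|\lambda|)\Im\lambda,\qquad
 \hbar\log\|\Phi\,(s_a)_\hbar\|\le\Im\theta_a ,
\end{gathered}
\end{equation}
where $K$ does not depend on $\hbar$. The last inequality is $U_a\ge0$. The
bound on $\Phi^{\pm1}$ follows from Gronwall's inequality, because $Q$ is
skew-Hermitian and its support at time $t$ lies in an interval independent
of $\hbar$.

Take any sequence $\hbar\to0$. For $s\in\A^n\setminus\{0\}$, the function
$\hbar\log\|\Phi s_\hbar\|$ differs by at most $K(1+|\lambda|)\Im\lambda$
from $\hbar\log\|s_\hbar\|$, which tends to $g(s)$ in $L^1_\loc$. After
cancelling the poles of the coefficients as in Subsection~\ref{sec:3.2},
these functions are subharmonic and locally uniformly bounded above. Since
$\A^n$ is countable, there is a subsequence along which
\[
 \hbar\log\|\Phi s_\hbar\|\to\nu(s)\quad\text{in }L^1_\loc(\RS_+)
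 \qquad\text{for all }s\ne0,
\]
with $\nu(s)$ subharmonic. Conditions (a)--(d) hold almost everywhere, by
the triangle inequality, Proposition~\ref{prop:geo} and \eqref{three}. Each
of them can be written as one or two inequalities between subharmonic
functions, so they hold everywhere. Thus $\nu$ is admissible.

For independent $t_1,\dots,t_n\in\A^n$, Hadamard's inequality and
$\det\Phi=1$ give
\[
 |(t_1\wedge\dots\wedge t_n)_\hbar|\le\prod_i\|\Phi\,(t_i)_\hbar\| .
\]
In the limit, $g(t_1\wedge\dots\wedge t_n)\le\sum_i\nu(t_i)$ everywhere. So
$\det\nu\ge0$, and $\det\nu\equiv0$ by Proposition~\ref{prop:det}.

Let $\nu'$ be any admissible norm. Then $\nu''=\max(\nu,\nu')$ is
admissible too, and Proposition~\ref{prop:det} gives
$\det\nu''\le0=\det\nu$. By Lemma~\ref{lem:lin}, part 3, we have
$\nu''=\nu$, that is, $\nu'\le\nu$. So $\nu$ is the largest admissible norm
$\nu^*$. If in addition $\det\nu'\equiv0$, the same lemma gives
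$\nu'=\nu^*$. This proves Theorem~\ref{thm:ext}. The limit does not depend
on the subsequence, which proves Theorem~\ref{thm:jost}. \qed

\subsection{Recovery of the intensities. Proof of Theorem~\ref{thm:weak}
and Corollary~\ref{cor}}\label{sec:4.3}
The mass $m_k$ appears when $\lambda\to\infty$ at fixed $\hbar$. We must
show that this limit commutes with $\hbar\to0$.

Fix $t$ and a bounded interval $J$. By \eqref{carl}, the two numbers
$m_k-I_R(u_k^-)$ and $M_k-m_k-I_R(u_k^+)$ are nonnegative. Their sum is
\begin{equation}\label{eta}
 \eta_k=M_k-I_R(\alpha_k)+I_R(\delta_k).
\end{equation}
By Proposition~\ref{prop:geo}, $\alpha_k\to\alpha_k^*$ in $L^1_\loc(\C)$,
so this convergence holds up to the real axis. The right side of
\eqref{delta} is Lipschitz in $\alpha_k\geq0$ with constant $2|J|$.
Therefore
\[
 \limsup_{\hbar\to0}\int_JI_R(\delta_k)\,dx
 \le I_R\Bigl(\frac{8(\alpha_k^*)^2}{\gamma\Im\lambda}\Bigr)=O(R^{-2}).
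\]
Here we used $\alpha_k^*=O(1/|\lambda|)$ and the factor $\sin\vartheta$ in
\eqref{IR}. Since $I_R(\alpha_k^*)=M_k+O(1/R)$, it follows that
\begin{equation}\label{etasmall}
 \limsup_{\hbar\to0}\int_J\eta_k\,dx=O(1/R).
\end{equation}
Put $p_a=m_a+M_{a-1}-m_{a-1}$. From \eqref{sand} we get
\begin{equation}\label{pa}
 |p_a-I_R(U_a)|\le\sum_{k=1}^{n-1}\bigl(\eta_k+I_R(\delta_k)\bigr).
\end{equation}

For each $x$, Theorem~\ref{thm:jost} gives $U_a\to U_a^*$ in
$L^1_\loc(\C_+)$. By the first bound in \eqref{sand}, the $U_a$ are
uniformly integrable up to the real axis. Hence $I_R(U_a)\to I_R(U_a^*)$,
boundedly in $x$. With \eqref{etasmall} and \eqref{pa} this gives
\[
 \limsup_{\hbar\to0}\int_J|p_a-I_R(U_a^*)|\,dx=O(1/R).
\]
By Lemma~\ref{lem:carl}, $I_R(U_a^*)$ is nondecreasing in $R$. It is at
most $\sum_kI_R(\alpha_k^*)$, which is bounded for large $R$. So it
converges boundedly to the finite limit $p_a^*$, and $p_a\to p_a^*$ in
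$L^1(J)$.

Since $m_k=\sum_{a\le k}(p_a-M_{a-1})$, we obtain
$m_k(\cdot,t)\to m_k^*(\cdot,t)$ in $L^1_\loc(\R)$. The measures
$\rho_k(\cdot,t)\,dx$ have mass $M_k$ and supports in a fixed interval, so
they converge weakly. This proves part 1.

As $0\le m_k\le M_k$, dominated convergence gives $m_k\to m_k^*$ in
$L^1_\loc(\R^2)$. Part 2 follows from $\partial_tm_k=-j_k$. For $n=3$,
\eqref{rho} shows that the three formulas of part 3 are exact identities
when $m_k^*$ is replaced by $m_k$. So the intensities converge in
$\mathcal D'(\R^2)$. They are nonnegative with locally bounded mass, and so
they converge as measures. This proves the theorem.

On a compact subset of $\R^2$ the solution depends only on the data in a
bounded interval that is independent of $\hbar$. Cutting the data off
outside this interval proves the first statement of the corollary. For the
second, $q(x/\hbar,t/\hbar)$ solves \eqref{twri} with the same two constant
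states. \qed

\subsection{Proof of Theorem~\ref{thm:man}}\label{sec:4.4}
Write $\psi$ as a row vector. Put $\Sigma=\diag(1,-1,\dots,-1)$ and
\[
 C=\Sigma-\frac{\operatorname{tr}\Sigma}{n}I,\qquad
 Q=\begin{pmatrix}0&\psi\\-\psi^*&0\end{pmatrix},\qquad
 B=\frac i2\Sigma(\hbar Q_x-Q^2).
\]
The matrices $Q$ and $B$ are skew-Hermitian of trace zero. The Lax pair of
\eqref{man} consists of the first equation in \eqref{lax} and
\begin{equation}\label{mant}
 \hbar\Psi_t=(-i\lambda^2C+\lambda Q+B)\Psi .
\end{equation}
Now $c_1>c_2=\dots=c_n$. We use only $k=1$, for which
$\rho_1=\|\psi\|^2/2$.

If $\psi=\psi^{(j)}$ on the $j$th interval, the eigenvalues of
$-i\lambda C+Q^{(j)}$ are $-i\lambda c_n$, with multiplicity $n-2$, and
\[
 -\tfrac i2\lambda(c_1+c_n)\mp i\sqrt{\lambda^2+\|\psi^{(j)}\|^2}.
\]
We define $\RS$, $\A$ and $S$ as before, with one spectral projection for
each distinct eigenvalue. All eigenvalues have the form
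$i\beta\lambda+O(1/\lambda)$. The one asymptotic to $-i\lambda c_1$ is
simple and satisfies \eqref{xi}. So Proposition~\ref{prop:geo} holds for
$k=1$ with the same proof. In Definition~\ref{def:adm} we take
\begin{equation}\label{mandata}
 \theta_a=c_a(\lambda x+\lambda^2t),\qquad s_1=e_1,\qquad
 s_a=S^{-1}e_a\quad(a\ge2).
\end{equation}
Then $s_1\wedge\dots\wedge s_n=\Delta_1$, and Proposition~\ref{prop:det}
holds with the same proof.

It remains to construct $\Phi$ with the properties \eqref{three} and to
verify Lemma~\ref{lem:mass}. Fix $\hbar$ and $t$. Approximate the initial
datum in $L^2$ by smooth functions with a common compact support. The
corresponding Schwartz solutions converge to $\psi$ in $L^2$, locally
uniformly in time, by the well-posedness theorem of \cite{Ts}, whose proof
applies to systems without change.

For an approximate solution, let $\Phi$ solve both Lax equations and equal
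$\Phi_-$ at time zero. It is entire in $\lambda$ and has determinant one.
The Hermitian part of the matrix in \eqref{mant} is
$O\bigl(|\Im\lambda|(|\lambda|+\|\psi\|)\bigr)$. By conservation of mass
there is an $x_*\in[0,1]$ such that the integral of $\|\psi(x_*,\cdot)\|$
between $0$ and $t$ is at most $|t|\,\|\psi\|_{L^2}$. Apply Gronwall's
inequality along the broken line through $(x_*,0)$ and $(x_*,t)$. This
gives the bound on $\Phi^{\pm1}$ in \eqref{three}, uniformly in $\hbar$ and
in the approximation.

Put $\Phi_-=\Phi$ and $\Phi_+=\Phi S_\hbar^{-1}$ at time $t$. By the
standard time evolution of Jost solutions \cite{Ma}, for $\lambda\in\C_+$
we have $e^{i\theta_1/\hbar}\Phi_-e_1\to e_1$ as $x\to-\infty$, and
$e^{i\theta_a/\hbar}\Phi_+e_a\to e_a$ as $x\to+\infty$ for $a\ge2$. The
computation in \eqref{mono} shows that these $n$ vectors have norm at most
one. This is the last inequality in \eqref{three}. Lemma~\ref{lem:mass}
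holds for $k=1$, since its proof uses only $c_k>c_{k+1}$, the
normalizations at $\pm\infty$, and $Q(\cdot,t)\in L^1\cap L^2$.

Now remove the approximation. By Montel's theorem the matrices
$\Phi(0,t;\cdot)$ converge along a subsequence. By the $x$-equation,
$\Phi(x,t;\cdot)$ then converges for every $x$. The scattering matrices and
the masses $m_1$ converge as well. The limit satisfies \eqref{three}, and
Fatou's lemma shows that it satisfies \eqref{carl} and \eqref{delta}.

So Subsection~\ref{sec:4.2} applies. In Subsection~\ref{sec:4.3} we now
have $U_1=u_1^-\le\alpha_1$ and $0\le m_1-I_R(U_1)\le\eta_1$. The argument
given there shows that $m_1(\cdot,t)\to p_1^*(\cdot,t)$ in $L^1_\loc(\R)$.
Differentiating in $x$ proves the theorem. \qed

\section{Conclusion}
For all step data we have obtained:
\begin{enumerate}
\item An \textbf{extremal problem} on the Riemann surface of the data. Its
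 solution is characterized by the single relation $\det\nu=0$, which has
 the same form at every $(x,t)$.
\item The \textbf{exponential asymptotics} of every combination of Jost
 solutions with coefficients in $\A$.
\item The \textbf{weak semiclassical limit for all times} of the exact
 solutions: the three intensities of \eqref{twri}, the densities $\rho_k$
 and fluxes $j_k$ of the $n$-wave system, and the mass density of the
 Manakov system.
\end{enumerate}
The following questions are not settled here.
\begin{itemize}
\item We do not treat smooth packets or the soliton ensembles of
 \cite{BJM}. We prove no continuity of the limit with respect to the data,
 so the density of step functions does not extend the theorem to other
 data.
\item We do not solve the extremal problem in closed form, and we give no
 pointwise description of the oscillations.
\item The estimates of Subsection~\ref{sec:4.1} use that $Q$ is
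 skew-Hermitian. They do not cover the backscattering and explosive regimes
 of the three-wave interaction.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AKV} A.~I.~Aptekarev, A.~B.~J.~Kuijlaars, W.~Van Assche,
Asymptotics of Hermite-Pad\'e rational approximants for two analytic
functions with separated pairs of branch points (case of genus $0$),
Int. Math. Res. Pap. (2008), rpm007.
\bibitem{BE} S.~Boucksom, D.~Eriksson, Spaces of norms, determinant of
cohomology and Fekete points in non-Archimedean geometry, Adv. Math. 378
(2021), 107501.
\bibitem{BJM} R.~J.~Buckingham, R.~M.~Jenkins, P.~D.~Miller, Semiclassical
soliton ensembles for the three-wave resonant interaction equations, Comm.
Math. Phys. 354 (2017), 1015--1100.
\bibitem{CS} R.~R.~Coifman, S.~Semmes, Interpolation of Banach spaces,
Perron processes, and Yang-Mills, Amer. J. Math. 115 (1993), 243--278.
\bibitem{CIL} M.~G.~Crandall, H.~Ishii, P.-L.~Lions, User's guide to
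viscosity solutions of second order partial differential equations, Bull.
Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{EJLM} N.~M.~Ercolani, S.~Jin, C.~D.~Levermore, W.~D.~MacEvoy, The
zero-dispersion limit for the odd flows in the focusing Zakharov-Shabat
hierarchy, Int. Math. Res. Not. (2003), 2529--2564.
\bibitem{ES} A.~Eremenko, M.~Sodin, Distribution of values of meromorphic
functions and meromorphic curves from the standpoint of potential theory,
St. Petersburg Math. J. 3 (1992), 109--136.
\bibitem{EG} L.~C.~Evans, R.~F.~Gariepy, Measure Theory and Fine Properties
of Functions, CRC Press, 1992.
\bibitem{GI} O.~Goldman, N.~Iwahori, The space of $p$-adic norms, Acta
Math. 109 (1963), 137--177.
\bibitem{Ho} L.~H\"ormander, Notions of Convexity, Birkh\"auser, 1994.
\bibitem{JM} R.~Jenkins, K.~D.~T.-R.~McLaughlin, Semiclassical limit of
focusing NLS for a family of square barrier initial data, Comm. Pure Appl.
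Math. 67 (2014), 246--320.
\bibitem{Ka} S.~Kamvissis, Semiclassical focusing NLS with barrier data,
arXiv:math-ph/0309026.
\bibitem{KMM} S.~Kamvissis, K.~D.~T.-R.~McLaughlin, P.~D.~Miller,
Semiclassical Soliton Ensembles for the Focusing Nonlinear Schr\"odinger
Equation, Ann. of Math. Studies 154, Princeton, 2003.
\bibitem{KR} S.~Kamvissis, E.~A.~Rakhmanov, Existence and regularity for an
energy maximization problem in two dimensions, J. Math. Phys. 46 (2005),
083505; corrected version arXiv:0907.5571.
\bibitem{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit, C.~Simpson, Harmonic maps
to buildings and singular perturbation theory, Comm. Math. Phys. 336
(2015), 853--903.
\bibitem{Kaup} D.~J.~Kaup, The three-wave interaction -- a nondispersive
phenomenon, Stud. Appl. Math. 55 (1976), 9--44.
\bibitem{KRB} D.~J.~Kaup, A.~Reiman, A.~Bers, Space-time evolution of
nonlinear three-wave interactions I, Rev. Mod. Phys. 51 (1979), 275--309.
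\bibitem{LL} P.~D.~Lax, C.~D.~Levermore, The small dispersion limit of the
Korteweg-de Vries equation I--III, Comm. Pure Appl. Math. 36 (1983).
\bibitem{LM} G.~Lyng, P.~D.~Miller, The $N$-soliton of the focusing
nonlinear Schr\"odinger equation for $N$ large, Comm. Pure Appl. Math. 60
(2007), 951--1026.
\bibitem{Ma} S.~V.~Manakov, On the theory of two-dimensional stationary
self-focusing of electromagnetic waves, Sov. Phys. JETP 38 (1974),
248--253.
\bibitem{Mi} M.~D.~Mitchell, The small-dispersion limit of the intermediate
long wave equation via semiclassical soliton ensembles, arXiv:2602.03063.
\bibitem{Nu} J.~Nuttall, Asymptotics of diagonal Hermite-Pad\'e
polynomials, J. Approx. Theory 42 (1984), 299--386.
\bibitem{St} N.~Steinmetz, Eine Verallgemeinerung des zweiten
Nevanlinnaschen Hauptsatzes, J. Reine Angew. Math. 368 (1986), 134--141.
\bibitem{Ta} L.~Tartar, Some existence theorems for semilinear hyperbolic
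systems in one space variable, MRC Technical Summary Report 2164,
University of Wisconsin, 1980.
\bibitem{TVZ} A.~Tovbis, S.~Venakides, X.~Zhou, On semiclassical (zero
dispersion limit) solutions of the focusing nonlinear Schr\"odinger
equation, Comm. Pure Appl. Math. 57 (2004), 877--985.
\bibitem{Ts} Y.~Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger
equations and nonlinear groups, Funkcial. Ekvac. 30 (1987), 115--125.
\bibitem{ZM} V.~E.~Zakharov, S.~V.~Manakov, The theory of resonance
interaction of wave packets in nonlinear media, Sov. Phys. JETP 42 (1975),
842--850.
\end{thebibliography}
\end{document}
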